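\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\PP}{\mathbb P}

\begin{document}
\title{Universality for level and Gorenstein Hilbert functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{2020 {\em Mathematics Subject Classification.} Primary: 13D40; Secondary: 13E10, 13H10, 05B35.}

\begin{abstract}
From any finite system of polynomial equations with integer coefficients we compute a sequence which is the Hilbert function of an artinian Gorenstein algebra over an infinite field $k$ if and only if the system has a solution in $k$. We prove the same for the level Hilbert functions that force the Weak Lefschetz Property. In particular, level and Gorenstein Hilbert functions depend on the characteristic, which disproves a conjecture of Migliore and Zanello, and we determine all the sets of characteristics that arise. Over $\mathbb Q$, recognizing these Hilbert functions is equivalent to Hilbert's tenth problem for $\mathbb Q$.
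\end{abstract}

\maketitle

\section{Introduction}

Macaulay described the Hilbert functions of standard graded algebras by numerical inequalities in which the base field plays no role. Since the work of Stanley \cite{St}, a central problem in the subject has been to find such a description for Gorenstein algebras, and more generally for level algebras. The problem is closely tied to the Weak Lefschetz Property (WLP). For arbitrary artinian algebras there are numerical descriptions of the Hilbert functions that allow the WLP \cite{HMNW} and of those that force it \cite{MZ1}. In \cite{MZ2}, Migliore and Zanello asked for a characterization of the level Hilbert functions that force the WLP, and they singled out the lack of a description of level Hilbert functions as the obstacle. We are thus led to the following:

\medskip

\noindent {\bf Question:} {\em Is there a theorem like Macaulay's for Gorenstein Hilbert functions, for level Hilbert functions, or for the level Hilbert functions that force the WLP?}

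\medskip

There are complete answers for level algebras of codimension 2 \cite{Ia}, for Gorenstein algebras of codimension 3 \cite{St}, and for Gorenstein algebras with the WLP \cite{Ha}. Beyond these cases the Hilbert functions need not be unimodal \cite{St, BI, Bo, Za}, and much of the literature concerns bounds and the classification of short sequences (cf.\ \cite{GHMS, MNZ, MZ3}). An explicit characterization has been regarded as hopeless in practice, but the answer was still expected to be insensitive to the field. Indeed, Migliore and Zanello conjectured in \cite{MZ4} that a sequence which is level in one characteristic is level in every characteristic.

We show that the conjecture is false, already for Gorenstein algebras, and that all three parts of the Question have a negative answer. Each of these sets of sequences encodes the solvability of arbitrary polynomial equations.

\begin{theorem} \label{main}
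Let $\mathfrak X$ be an affine scheme of finite type over $\mathbb Z$. There are finite sequences $\underline b$ and $\underline h$, computable from equations for $\mathfrak X$, such that for every infinite field $k$ the following are equivalent:
\begin{enumerate}
\item $\mathfrak X$ has a $k$-rational point;
\item $\underline b$ is the Hilbert function of an artinian level $k$-algebra;
\item $\underline h$ is the Hilbert function of an artinian Gorenstein $k$-algebra.
\end{enumerate}
Furthermore, every level $k$-algebra with Hilbert function $\underline b$ has the WLP.
\end{theorem}

For instance, there is a Gorenstein Hilbert function that occurs only in characteristic 2, one that occurs in every characteristic except 2, and one that occurs over $\mathbb C$ but not over $\mathbb R$. Corollary \ref{characteristics} determines all the possible sets of characteristics. Corollary \ref{H10} shows that, over any infinite field, recognizing Gorenstein Hilbert functions is algorithmically equivalent to deciding the solvability of polynomial systems.

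Our starting point is the universality theorem for matroids of Mn\"ev, Sturmfels and Lafforgue \cite{Mn, Stu, La}. It has been transferred to many other realization problems; see \cite{Ca} for a statement of the same form as ours, about divisors on graphs. The difficulty in our setting is that a Hilbert function carries very little information. Every ideal degenerates to a monomial ideal with the same Hilbert function, and monomial ideals exist over every field. All such degenerations have to be excluded by the condition on the socle alone.

After a section of background material, the proof has three steps. In Section \ref{config sect} we encode a matroid in the Hilbert polynomials of a chain of unions of hypersurfaces lying in linear spaces of different dimensions. In Section \ref{level sect} we construct $\underline b$. Its increasing part forces a chain of schemes with the required Hilbert polynomials, and its decreasing part excludes the additional components that a degeneration would produce. In Section \ref{gor sect} we pass from $\underline b$ to a symmetric sequence $\underline h$ so extremal that a level algebra with Hilbert function $\underline b$ can be recovered from any Gorenstein algebra with Hilbert function $\underline h$.


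\section{Background and preparatory results}

Throughout, $k$ is an infinite field of any characteristic and $R = k[x_1,\dots,x_r]$. Algebras are standard graded, and ideals and modules are graded. We write $h_W$ and $p_W$ for the Hilbert function and Hilbert polynomial of a finitely generated module $W$, or of a subscheme $W \subset \PP^{r-1}$. Supports are taken in $\PP^{r-1}$, and unions and intersections are scheme-theoretic. If the support of $W$ has dimension at most $c$, then $\deg_c W$ denotes $c!$ times the coefficient of $j^c$ in $p_W(j)$. We set $\Delta P(j) = P(j)-P(j-1)$.

An artinian algebra $B = B_0 \oplus \dots \oplus B_w$ is {\em level of type $t$ and socle degree $w$} if its socle is $B_w$ and $\dim B_w = t$. It is {\em Gorenstein} if moreover $t=1$. We grade the dual module by $(B^\vee)_j = (B_{w-j})^*$, so that $B$ is level if and only if $B^\vee$ is generated in degree 0. A sequence is {\em level} (resp.\ {\em Gorenstein}) {\em over $k$} if it is the Hilbert function of such a $k$-algebra. We say that $B$ has the {\em WLP} if multiplication by a general linear form has maximal rank from each degree to the next.

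By Macaulay duality, the level quotients of $R$ of socle degree $w$ are obtained from linear functionals $\lambda_1,\dots,\lambda_t$ on $R_w$, not all zero. The Hilbert function in degree $j$ is the rank of the pairing
\begin{equation} \label{pairing}
R_j \times (R_{w-j})^{\oplus t} \longrightarrow k, \qquad (G; G_1,\dots,G_t) \mapsto \textstyle\sum_\alpha \lambda_\alpha (GG_\alpha).
\end{equation}

If $n = \binom{n_d}{d} + \dots + \binom{n_i}{i}$ with $n_d > \dots > n_i \geq i \geq 1$, we put
\[
n^{\langle d \rangle} = \binom{n_d+1}{d+1} + \dots + \binom{n_i+1}{i+1}, \qquad
n_{\langle d \rangle} = \binom{n_d-1}{d} + \dots + \binom{n_i-1}{i}.
\]
Both are zero for $n=0$.

\begin{theorem}
Let $A = R/I$, let $L$ be a general linear form, and let $d \geq 1$.
\begin{itemize}
\item[i)] {\em (Macaulay)} $h_A(d+1) \leq h_A(d)^{\langle d \rangle}$.
\item[ii)] {\em (Gotzmann)} If equality holds and $I$ is generated in degrees $\leq d$, then $h_A(j+1) = h_A(j)^{\langle j \rangle}$ for all $j \geq d$.
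\item[iii)] {\em (Green)} $h_{A/LA}(d) \leq h_A(d)_{\langle d \rangle}$.
\end{itemize}
\end{theorem}

\begin{proof}
These are Theorems 4.2.10, 4.3.3 and 4.2.12 of \cite{BH}.
\end{proof}

The Hilbert polynomials of algebras, over any field, are the polynomials
\[
P(j) = \sum_{l=1}^{\gamma} \binom{j+c_l-l+1}{c_l}, \qquad c_1 \geq \dots \geq c_\gamma \geq 0
\]
(cf.\ \cite{BH}, Section 4.3). We write $\gamma = \gamma(P)$. If $P$ has this form, then so do $\Delta P$ and $P+n$ for any integer $n \geq 0$, and $P(j+1) = P(j)^{\langle j \rangle}$ for $j \geq \gamma(P)$. The theorems of Macaulay and Gotzmann therefore give:

\begin{lemma} \label{persist}
Suppose that $h_{R/I}$ agrees with a Hilbert polynomial $P$ in degrees $d$ and $d+1$, where $d \geq \max\{\gamma(P),1\}$. Then the ideal $J = (I_{\leq d})$ satisfies $h_{R/J}(j) = P(j)$ for all $j \geq d$.
\end{lemma}

\begin{remark} \label{bounds}
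We will use the classical uniform bounds for polynomial ideals (see \cite{Se} and \cite{BM}, Section 3). If $\mathfrak a, \mathfrak b \subset R$ are generated in degrees $\leq d$, then the following are bounded by a computable function of $r$ and $d$, independent of $k$:
\begin{enumerate}
\item the numbers and the degrees of the minimal generators of $\mathfrak a \cap \mathfrak b$, of $\mathfrak a : \mathfrak b$, and of the syzygies of $\mathfrak a$;
\item the coefficients of $p_{R/\mathfrak a}$, and the degree from which $h_{R/\mathfrak a} = p_{R/\mathfrak a}$;
\item the arithmetic degree of $\mathfrak a$, and hence $\deg_c W$ for every submodule $W \subset R/\mathfrak a$ whose support has dimension $\leq c$.
\end{enumerate}
\end{remark}

\begin{definition}
An {\em $(a,D)$-hypersurface} is a subscheme of $\PP^{r-1}_k$ defined by one non-zero form of degree $D$ in a linear subspace of dimension $a+1$. Its Hilbert function and polynomial are denoted by $h_{a,D}$ and $p_{a,D}$.
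\end{definition}

The next lemma is a form of the familiar fact that plane curves have the largest genus for their degree. We include a proof because the field of definition matters to us.

\begin{lemma} \label{hypersurface}
Let $2 \leq a \leq r-2$. If $p_{R/J} - p_{a,D}$ has degree at most $a-2$, then $J \subset I_T$ for some $(a,D)$-hypersurface $T$ defined over $k$.
\end{lemma}

\begin{proof}
Let $\Sigma = k[y_0,\dots,y_a]$ be a linear Noether normalization of $R/J$, with fraction field $\Phi$. Let $A$ be the quotient of $R/J$ by its $\Sigma$-torsion; it has rank $D$. Let $F_i \subset A \otimes_\Sigma \Phi$ be the $\Phi$-span of the forms of degree $\leq i$, and let $\epsilon_i = \dim_\Phi F_i/F_{i-1}$. Since $F_{i+1} = F_1F_i$, the $\epsilon_i$ are positive until their sum reaches $D$. Hence $\sum i \epsilon_i \leq \binom D2$, with equality only if $\epsilon_0 = \dots = \epsilon_{D-1} = 1$.

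Now $A$ contains a free submodule $E = \bigoplus \Sigma(-i)^{\epsilon_i}$, and
\[
p_E(j) - p_{a,D}(j) = \Big( \binom D2 - \sum i\epsilon_i \Big) \frac{j^{a-1}}{(a-1)!} + \hbox{(lower terms)}.
\]
The hypothesis therefore forces $E = \bigoplus_{i<D} \Sigma(-i)$, and it forces $A/E$ to have codimension at least 2 over $\Sigma$. Then $\operatorname{Ext}^1_\Sigma(A/E,E) = 0$, and since $A$ is torsion-free we get $A = E$. Thus $h_A = h_{a,D}$. It follows that $A$ is the quotient of a polynomial ring in $a+2$ variables by one form of degree $D$.
\end{proof}

The following inequality is the way in which we will use the type.

\begin{lemma} \label{type bound}
Let $B = R/I$ be level of type $t$ and socle degree $w$. For every ideal $J \subset I$, every form $f$ and every $0 \leq j \leq w$,
\[
t \, h_{R/(J:f)}(j - \deg f) \leq t \, h_{R/J}(j) - h_B(w-j) + h_{R/(I:f)}(w-j).
\]
\end{lemma}

\begin{proof}
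The module $B^\vee/fB^\vee$ is generated over $R/(J,f)$ by $t$ elements of degree 0. So its dimension in degree $j$ is at most $t\,h_{R/J}(j) - t\,h_{R/(J:f)}(j-\deg f)$. By duality, $\dim (fB^\vee)_j$ is the rank of multiplication by $f$ on $B_{w-j}$, which is $h_{R/(I:f)}(w-j)$. These two dimensions add up to $h_B(w-j)$.
\end{proof}

Finally we recall two results about matroids.

\begin{theorem}[Rado; see \cite{Ox}, Section 11.2] \label{rado}
Let $V_1,\dots,V_s$ be non-empty subsets of a finite-dimensional vector space. The largest dimension of the span of vectors $v_1 \in V_1, \dots, v_s \in V_s$ is the minimum, over all $\Omega \subset \{1,\dots,s\}$, of
\[
\dim \big\langle \textstyle\bigcup_{l \in \Omega} V_l \big\rangle + s - |\Omega|.
\]
\end{theorem}

A simple matroid $M$ of rank 3 is a finite set of {\em elements}, together with at least two subsets called {\em flats}, each of size at least 2, such that any two elements lie in exactly one flat. It is {\em realizable over $k$} if its elements can be represented by distinct points of $\PP^2(k)$ so that three points are collinear exactly when the elements lie in a flat.

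\begin{theorem}[\cite{La}, Theorem I.14; \cite{Ca}, Theorem 5.3] \label{mnev}
From equations for an affine scheme $\mathfrak X$ of finite type over $\mathbb Z$, one can construct a simple matroid of rank 3 which is realizable over an infinite field $k$ if and only if $\mathfrak X(k) \neq \emptyset$.
\end{theorem}

More precisely, the cited proofs explicitly construct a matroid whose realization space is an open subset of some $\mathfrak X \times \mathbb A^n$ projecting onto $\mathfrak X$. Since $k$ is infinite, the fiber over a $k$-point has a $k$-point.


\section{Configurations of hypersurfaces} \label{config sect}

From now on we fix a simple matroid $M$ of rank 3. We form a graph whose vertices are the elements and the flats of $M$. Any two elements are adjacent, no two flats are adjacent, and an element is adjacent to exactly the flats that contain it. We number the vertices $1,\dots,\nu$ and write $i \sim l$ for adjacency.

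\begin{lemma} \label{graph}
Suppose that some projective space over $k$ contains linear subspaces $U_1,\dots,U_\nu$ of dimension 4 such that, for $i \neq l$, the space $U_i \cap U_l$ has dimension 3 if $i \sim l$ and dimension at most 2 otherwise. Then $M$ is realizable over $k$.
\end{lemma}

\begin{proof}
We may assume that the ambient dimension is at least 6. Cut by a general subspace of codimension 3, and then project generically to $\PP^3$. We obtain distinct lines, which meet exactly when their indices are adjacent. The lines attached to the elements meet pairwise, so they are all coplanar or all concurrent. Applying the duality of $\PP^3$ if necessary, we may assume that they lie in a plane $\Pi$.

The line attached to a flat $F$ misses the line of some element, so it meets $\Pi$ in a single point. This point lies on the line of an element exactly when the element is in $F$. Hence the lines in $\Pi$, as points of the dual plane, realize $M$.
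\end{proof}

Set
\[
N = \nu+2, \qquad a_i = 2i+3 \ \ (1 \leq i \leq \nu+1), \qquad r = a_{\nu+1}+1+\sum_{i=1}^{\nu}(a_i-3), \qquad a_N = r-2 .
\]
Note that $a_i \geq a_{i-1}+2$ for $2 \leq i \leq N$. A {\em configuration} is a sequence $T_1,\dots,T_N$ in $\PP^{r-1}$, where $T_i$ is an $(a_i,D_i)$-hypersurface. Here $D_{\nu+1} = D_N = 1$, so $\Lambda = T_{\nu+1}$ is a linear space and $T_N$ is a hyperplane. For $i \leq \nu$ we write $\Lambda_i$ for the linear space of dimension $a_i+1$ containing $T_i$, and $f_i$ for the equation of $T_i$ in $\Lambda_i$. We put
\[
X_0 = \emptyset, \qquad X_i = T_1 \cup \dots \cup T_i .
\]
Using Remark \ref{bounds}, we choose $D_1,\dots,D_\nu$ successively so that
\begin{itemize}
\item[(a)] $D_i > \nu + D_1 + \dots + D_{i-1}$;
\item[(b)] $D_i$ exceeds the arithmetic degree of $I_{\Lambda_i} + I_{X_{i-1}}$, for every choice of $k$, of $\Lambda_i$ and of $T_1,\dots,T_{i-1}$.
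\end{itemize}

We now define the numerical data. For $l < m \leq \nu$, let $Q_{lm}$ be the Hilbert polynomial of a complete intersection of type $(D_l,D_m)$, taken in $\PP^3$ if $l \sim m$ and in $\PP^2$ otherwise. Call a triple of vertices {\em special} if it consists of two elements and the flat containing them. For $0 \leq i \leq \nu$ put
\[
P_i = \sum_{l \leq i} p_{a_l,D_l} - \sum_{l<m\leq i} Q_{lm} + \sum_{\substack{l<m<n\leq i \\ \{l,m,n\} \ \mathrm{special}}} D_lD_mD_n .
\]
Also put
\[
H' = h_{a_{\nu+1},1} + \sum_{i=1}^\nu (h_{a_i,D_i} - h_{3,D_i}), \qquad
H(j) = \dim R_j - \dim R_{j-1} + H'(j-1),
\]
and let $P_{\nu+1}$ and $P_N$ be the polynomials that agree with $H'$ and $H$, respectively, in large degrees. All of these depend only on $M$. Since $H'(0) = 1$ and $H'(1) = r$, we have
\begin{equation} \label{basic}
H(j) = \dim R_j \ \ (j \leq 2), \qquad \deg (P_i - p_{a_i,D_i}) \leq a_i-2 \ \ (1 \leq i \leq N).
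\end{equation}

\begin{proposition} \label{config exists}
If $M$ is realizable over $k$, then there is a configuration of varieties, each rational over $k$, such that $p_{X_i} = P_i$ for all $i$ and $h_{X_N} = H$.
\end{proposition}

\begin{proof}
Represent the elements of $M$, dually, by lines in a plane of $\PP^3$. Represent each flat by a general line of $\PP^3$ through the corresponding point. Two of these $\nu$ lines meet exactly when their indices are adjacent. Three concurrent lines fail to be coplanar exactly when their indices form a special triple.

Place $\PP^3$ in $\Lambda = \PP^{2\nu+5}$, choose a plane $K \subset \Lambda$ disjoint from it, and let $U_i$ be the span of $K$ and the $i$-th line. As coordinates on $\PP^{r-1}$ we take those of $\Lambda$, together with a block $z_i = (z_{i,1},\dots,z_{i,2i})$ for each $i \leq \nu$. Let $\Lambda_i$ be defined by the equations of $U_i$ in $\Lambda$ and by the blocks $z_l$ with $l \neq i$. Then $\Lambda_i \cap \Lambda = U_i$ and $\Lambda_i \cap \Lambda_l = U_i \cap U_l$. Let
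\[
f_i = g_i + z_{i,1} z_{i,2}^{D_i-1},
\]
where $g_i$ is a general form of degree $D_i$ on $\Lambda$. Then $T_i$ is integral, and its open subset $z_{i,2} \neq 0$ is an affine space. Finally let $T_N$ be a general hyperplane.

To compute Hilbert polynomials we may pass to the algebraic closure. Consider first the indices $\leq \nu$. Since the $g_i$ are general, $T_l \cap T_m$ has Hilbert polynomial $Q_{lm}$, and no four of the $T_i$ meet. Three of them, $T_l,T_m,T_n$ with $l<m<n$, meet only when the three lines are concurrent. In that case they meet in $D_lD_mD_n$ reduced points of $U_l \cap U_m \cap U_n = \PP^3$. The natural map
\[
\pi : \mathcal O_{T_n \cap X_{n-1}} \longrightarrow \bigoplus_{l<n} \mathcal O_{T_n \cap T_l}
\]
is an isomorphism away from these points. At such a point there is a regular system of parameters $f_l,f_m,f_n,x,y,v,z_l,z_m,z_n,z'$ in which
\[
I_{T_l} = (f_l,x,v,z_m,z_n,z'), \qquad I_{T_m} = (f_m,y,v,z_l,z_n,z').
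\]
Here $x,y,v$ define the common point of the three lines in $\PP^3$, and $z'$ denotes the remaining coordinates. Thus
\[
I_{T_l} \cap I_{T_m} = (v,z_n,z') + (f_l,x,z_m)(f_m,y,z_l).
\]

\medskip

\noindent \underline{\it Case 1}: the triple is special. We may take $I_{T_n} = (f_n,x,y,z_l,z_m,z')$. The completed local ring of $T_n \cap X_{n-1}$ is $k[[f_l,f_m]]/(f_lf_m)$. So $\pi$ is injective, with cokernel of length 1.

\medskip

\noindent \underline{\it Case 2}: the three lines are coplanar. We may take $I_{T_n} = (f_n,x+y,v,z_l,z_m,z')$. The completed local ring is $k[[f_l,f_m,x]]/(f_l,x)(f_m,x)$. So the kernel and the cokernel of $\pi$ both have length 1.

\medskip

Since $p_{X_n} = p_{X_{n-1}} + p_{T_n} - p_{T_n \cap X_{n-1}}$, it follows that $p_{X_i} = P_i$ for $i \leq \nu$.

Next, the injection
\[
I_\Lambda/I_{X_{\nu+1}} \longrightarrow \bigoplus_{i \leq \nu} (I_\Lambda + I_{T_i})/I_{T_i}
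\]
is onto, because the $i$-th summand is generated by the block $z_i$, which vanishes on the other $T_l$. The ideal $I_\Lambda + I_{T_i}$ is that of a $(3,D_i)$-hypersurface, so $h_{X_{\nu+1}} = H'$. Finally, $I_{X_N}$ is the product of $I_{X_{\nu+1}}$ and the equation of $T_N$, so $h_{X_N} = H$.
\end{proof}

In the converse, the $T_i$ need not be reduced, irreducible or general.

\begin{proposition} \label{config realizes}
Suppose that there is a configuration over $k$ such that $p_{X_i} - P_i$ is constant for every $i$, and such that $X_N$ lies on no quadric. Then $M$ is realizable over $k$.
\end{proposition}

\begin{proof}
The hypothesis determines the Hilbert polynomial of $T_i \cap X_{i-1}$ up to a constant. For $i \leq \nu$ we find that this scheme has dimension at most 1, and that
\begin{equation} \label{curve degree}
\deg_1 (T_i \cap X_{i-1}) = D_i \sum_{l<i, \ l \sim i} D_l .
\end{equation}
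In particular $\dim T_i \cap T_l \leq 1$, and hence $\dim \Lambda_i \cap \Lambda_l \leq 3$, for $l < i \leq \nu$.

Let $W = R/(I_{\Lambda_i} + I_{X_{i-1}})$. The supports of $W/f_iW$ and of $(0:_W f_i)$ have dimension at most 1, so that of $W$ has dimension at most 2. The exact sequence given by multiplication by $f_i$ yields
\[
\deg_1 (T_i \cap X_{i-1}) = D_i \deg_2 W + \deg_1 (0:_W f_i).
\]
The last term is less than $D_i$, by (b). Comparing with (\ref{curve degree}), we get
\[
\sum_{l<i, \ l \sim i} D_l = \deg_2 W = \sum_{l<i} \deg_2 (\Lambda_i \cap T_l),
\]
where the second equality holds because no surface lies on two of the $T_l$. The $l$-th term on the right is $D_l$ if $\dim \Lambda_i \cap \Lambda_l = 3$, and it is 0 or 1 otherwise. By (a), the sums of the $D_l$ over two different sets of indices differ by more than $\nu$. Therefore
\begin{equation} \label{adjacency}
\dim \Lambda_i \cap \Lambda_l = 3 \quad \hbox{if and only if} \quad i \sim l .
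\end{equation}

Similarly, $\Lambda \cap X_\nu$ has dimension 3, and
\[
\sum_{i \leq \nu} D_i = \deg_3 (\Lambda \cap X_\nu) = \sum_{i \leq \nu} \deg_3(\Lambda \cap T_i).
\]
Put $U_i = \Lambda \cap \Lambda_i$, which has dimension at most 4. The $i$-th term on the right is $D_i$ if $\dim U_i = 4$, and it is at most 1 otherwise. So every $U_i$ has dimension 4.

The spaces $\Lambda, \Lambda_1,\dots,\Lambda_\nu$ span $\PP^{r-1}$, since a hyperplane containing them would form, together with $T_N$, a quadric containing $X_N$. Passing to the underlying vector spaces, this says that the spaces $\Lambda_i/U_i$, of dimensions $a_i-3$, span $k^r/\Lambda$. The latter has dimension $\sum (a_i-3)$, so the sum is direct. Hence $\Lambda_i \cap \Lambda_l = U_i \cap U_l$ for $i \neq l$, and we conclude with (\ref{adjacency}) and Lemma \ref{graph}.
\end{proof}


\section{Level algebras} \label{level sect}

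One can decide whether a given polynomial is a Hilbert polynomial. If some $P_i$ is not, then $M$ is realizable over no infinite field, by Proposition \ref{config exists}. We set this trivial case aside, and assume in this section that all the $P_i$ are Hilbert polynomials.

For $1 \leq i \leq N$ put $E_i = P_i - P_{i-1}$, a polynomial of degree $a_i$ with positive leading coefficient. We now choose several integers, all independent of $k$. The order of the choices is important: the type is chosen before the degrees.

\medskip

\noindent {\it The type.} By Remark \ref{bounds}, there is an integer $C \geq 1$ with the following properties, for every configuration and every $0 \leq i \leq N$. The ideal $I_{X_i}$ has at most $C$ minimal generators. These and their minimal syzygies have degree at most $C$. For each $c$, the coefficient of $j^c$ in $P_i - p_{X_i}$ is at most $C/c!$. We fix an integer $t$ with
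\begin{equation} \label{choice of t}
t^{1/r} > (4C)^r \, r! \, .
\end{equation}

\noindent {\it The lowest degree.} Choose $d_{N+1} \geq 3$, greater than every $\gamma(\Delta P_i)$, so that in the range $j \geq d_{N+1}$:
\begin{itemize}
\item $h_{X_i}(j) = p_{X_i}(j)$ for every configuration and every $i$;
\item each $E_i$ is strictly increasing, and $E_i(j) > j$;
\item $h_{a_l,D_l}(j) \geq P_i(j) + j$ whenever $0 \leq i < l \leq N$.
\end{itemize}
Choose $\mu \geq 0$ so that $h_{R/(J:f)} = p_{R/(J:f)}$ in degrees $\geq \mu$ whenever $f$ is a quadric and $J$ is generated in degrees $\leq d_{N+1}+1$.

\medskip

\noindent {\it The other degrees.} We choose $d_N, d_{N-1},\dots,d_1$ in this order, and we set
\[
n_i = E_i(d_i), \qquad s_i = n_{i+1} + \dots + n_N, \qquad j_i = \Big\lfloor \frac{d_i}{2\,t^{1/a_i}} \Big\rfloor .
\]
Suppose that $d_{i+1},\dots,d_{N+1}$ have been chosen, so that $s_i$ is known. Let $\rho_i$ bound the degrees of the minimal generators of all ideals $(J:\mathfrak c) \cap I_{X_i}$, where $J$ is generated in degrees $\leq d_{i+1}+1$ and $\mathfrak c$ is generated in degrees $\leq C$. Choose $d_i$ so that
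\begin{gather}
j_i \geq d_{i+1} + \rho_i + \mu + 2, \qquad d_i > \gamma(P_i+s_i), \label{D1} \\
n_i \geq t\,E_i(j_i), \qquad n_i \geq t \dim R_{d_{N+1}+s_i}, \label{D2} \\
t \binom{j_i - \rho_i + c}{c} > t s_i + (2C)^r d_i^{\,c} \qquad (1 \leq c < a_i). \label{D3}
\end{gather}
These conditions hold for all large $d_i$. For the first part of (\ref{D2}), note that $tE_i(j_i)/E_i(d_i)$ tends to $2^{-a_i}$. For (\ref{D3}), divide by $d_i^{\,c}$. The right side then tends to $(2C)^r$, while the left side tends to
\[
\frac{t^{1-c/a_i}}{2^c c!} \geq \frac{t^{1/r}}{2^r r!} > (2C)^r
\]
by (\ref{choice of t}). Since the conditions are finitely many explicit inequalities, a suitable $d_i$ can be computed.

\medskip

Put $s = s_0$, so that $s > d_1$, and put $d_0 = s+1$ and $w = 2s+2$. For $u \in \{1,t\}$ define
\[
\varphi_u(j) =
\left\{
\begin{array}{ll}
uH(j), & j < d_{N+1}; \\
\min_{0 \leq i \leq N} \, (uP_i(j) + s_i), & j \geq d_{N+1}.
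\end{array}
\right.
\]

\begin{lemma} \label{values}
Let $0 \leq i \leq N$ and $j \geq d_{i+1}$. If $i \geq 1$, assume also that $uE_i(j) \leq n_i$. Then $\varphi_u(j) = uP_i(j) + s_i$.
\end{lemma}

\begin{proof}
The $l$-th term of the minimum, minus the preceding one, is $uE_l(j) - n_l$. For $l>i$ this is $\geq 0$, since $j \geq d_l$. For $l=i$ it is $\leq 0$ by assumption, and this also gives $j \leq d_i$. For $l<i$ we then have $j \leq d_{l+1} \leq j_l$, so it is $\leq 0$ by (\ref{D2}).
\end{proof}

In particular $\varphi_1(j) = \varphi_t(j) = s$ for $j \geq d_1$. So we may define $\underline b = (b_0,\dots,b_w)$ by
\[
b_j = \varphi_1(j), \qquad b_{w-j} = \varphi_t(j) \qquad (0 \leq j \leq s+1).
\]
By Lemma \ref{values} and (\ref{basic}), this sequence satisfies
\begin{align}
b_j &= P_i(j) + s_i && (0 \leq i \leq N, \ d_{i+1} \leq j \leq d_i), \label{left} \\
b_{w-j_i} &= tP_i(j_i) + s_i && (1 \leq i \leq N), \label{right} \\
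b_j &= \dim R_j, \quad b_{w-j} = t \dim R_j && (0 \leq j \leq 2). \label{ends}
\end{align}

\begin{proposition} \label{level exists}
If $M$ is realizable over $k$, then $\underline b$ is level over $k$.
\end{proposition}

\begin{proof}
Take the configuration of Proposition \ref{config exists}. Let $Z$ consist of $n_l$ general $k$-points of the affine cone over $T_l$, for each $l$, so that $|Z| = s$. Attach a general vector $v_q \in k^t$ to each $q \in Z$. Consider the maps
\[
\begin{array}{ll}
\alpha_j : R_j \rightarrow k^Z, & G \mapsto (G(q))_{q}, \\[2pt]
\alpha'_j : R_j^{\oplus t} \rightarrow k^Z, & (G_1,\dots,G_t) \mapsto \big( v_{q,1}G_1(q) + \dots + v_{q,t}G_t(q) \big)_q .
\end{array}
\]
We claim that for $j \leq w$ their ranks are $\varphi_1(j)$ and $\varphi_t(j)$.

The $T_l$ are rational over $k$, so their $k$-points are dense, and a general choice maximizes all of these ranks at once. By Theorem \ref{rado}, the maximal rank is the minimum over $\Omega \subset \{1,\dots,N\}$ of
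\[
\psi(\Omega) = u\, h_{\bigcup_{l \in \Omega} T_l}(j) + \sum_{l \notin \Omega} n_l ,
\]
with $u=1$ for $\alpha_j$ and $u=t$ for $\alpha'_j$. If $j < d_{N+1}$, then (\ref{D2}) shows that the minimum is attained at the full set, where the value is $uH(j)$.

If $j \geq d_{N+1}$, the initial segments $\{1,\dots,i\}$ give the values $uP_i(j)+s_i$. Suppose that $\Omega$ is not an initial segment. Let $i+1$ be its first missing index, and let $l > i+1$ belong to $\Omega$. If $j \geq s_{i+1}$, then
\[
\psi(\Omega) \geq u\,h_{T_l}(j) + n_{i+1} \geq uP_i(j) + j + n_{i+1} \geq uP_i(j) + s_i .
\]
If $j < s_{i+1}$, then $\psi(\Omega) \geq n_{i+1} \geq t \dim R_j \geq uP_N(j)$ by (\ref{D2}). This proves the claim.

Now apply (\ref{pairing}) to the functionals $\lambda_c(G) = \sum_{q \in Z} v_{q,c}\, G(q)$ on $R_w$, for $1 \leq c \leq t$. The pairing in degree $j$ is the dot product of the values of $\alpha_j$ and $\alpha'_{w-j}$. For $j \leq s+1$ the second map is onto, and for $j \geq s+1$ the first one is. So the rank is $b_j$ in both cases.
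\end{proof}

The converse is the heart of the paper. Its first step, which extracts subschemes from maximal growth of the first difference, follows the method of \cite{BGM}.

\begin{theorem} \label{level thm}
Let $B = R/I$ be a level $k$-algebra with Hilbert function $\underline b$. Then $B$ has the WLP, and $M$ is realizable over $k$.
\end{theorem}

\begin{proof}
Let $L$ be a general linear form. Since $b_s = s$, Green's theorem gives $(B/LB)_j = 0$ for $j \geq s$. In particular $\times L : B_s \rightarrow B_{s+1}$ is bijective, as $b_{s+1} = s$. Because $B$ is level, every non-zero element of degree $\leq s$ has a non-zero multiple of degree $s$. So $\times L$ is injective on $B_j$ for all $j \leq s$, and $B$ has the WLP.

\medskip

\noindent \underline{\it Step 1}: {\it construction of a configuration.} For $0 \leq i \leq N$, let $J_i$ be generated by the forms of $I$ of degree at most $d_{i+1}+1$. Thus $J_N \subset \dots \subset J_0 \subset I$.

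By (\ref{left}), $h_{R/(I,L)}(j) = \Delta P_i(j)$ for $d_{i+1} < j \leq d_i$. By Lemma \ref{persist}, $h_{R/(J_i,L)}(j) = \Delta P_i(j)$ for all $j > d_{i+1}$. Hence $(J_i,L)$ and $(I,L)$ agree in degrees $\leq d_i$. So any $G \in I$ of degree $\leq d_i$ can be written as $G'+LG''$ with $G' \in J_i$, and then $G'' \in I$ by the injectivity of $\times L$. By induction on the degree, $J_i$ and $I$ agree in degrees $\leq d_i$. We now apply Lemma \ref{persist} to $I$ in degree $d_i-1$, using (\ref{D1}) for $i \geq 1$ and $\gamma(s) = s$ for $i=0$. Together with (\ref{left}), it gives
\begin{equation} \label{HF of J}
h_{R/J_i}(j) = P_i(j) + s_i \qquad \hbox{for all } j \geq d_{i+1}.
\end{equation}

By (\ref{basic}) and Lemma \ref{hypersurface}, for each $i \geq 1$ there is an $(a_i,D_i)$-hypersurface $T_i$ over $k$ with $J_i \subset I_{T_i}$. These form a configuration. Since $J_i \subset J_l$ for $l \leq i$, we have $J_i \subset I_{X_i}$.

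\medskip

\noindent \underline{\it Step 2}: {\it each module $I_{X_i}/J_i$ has finite support.} For $i=0$ this follows from (\ref{HF of J}). Let $i \geq 1$, assume the statement for $i-1$, and suppose that the support of $I_{X_i}/J_i$ has dimension $c \geq 1$. The Hilbert polynomial of this module is $P_i + s_i - p_{X_i}$. So $c < a_i$ by (\ref{basic}). Furthermore, $\deg_c (I_{X_i}/J_i) \leq C$, because the constant $s_i$ does not contribute.

Let $\mathfrak p$ be the prime of a $c$-dimensional component of the support. Then $R/\mathfrak p$ has rank at most $C$ over a linear Noether normalization $k[y_0,\dots,y_c]$. Complete the $y$'s to a basis of $R_1$. The minimal polynomials over $k[y_0,\dots,y_c]$ of the other $r-1-c$ variables form a regular sequence of forms of degree $\leq C$. Let $\mathfrak c \subset \mathfrak p$ be the ideal that they generate.

Since $\mathfrak p$ is associated to $I_{X_i}/J_i$, it lies in the support of $((J_i : \mathfrak c) \cap I_{X_i})/J_i$. So some minimal generator $f$ of $(J_i:\mathfrak c) \cap I_{X_i}$ satisfies
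\[
\mathfrak c \subset (J_i : f) \subset \mathfrak p, \qquad \deg f \leq \rho_i .
\]
In particular,
\begin{equation} \label{lower}
h_{R/(J_i:f)}(j_i - \deg f) \geq \binom{j_i-\rho_i+c}{c}.
\end{equation}

On the other hand, $I_{X_{i-1}}/J_{i-1}$ has a presentation with at most $C$ generators, whose relations have degree at most $\max\{C, d_i+1\} = d_i+1$. (Note that $d_i \geq 2t^{1/a_i} > C$.) Its zeroth Fitting ideal $\mathfrak f$ is therefore generated in degrees $\leq C(d_i+1)$. By induction, $\mathfrak f$ has finitely many zeros in $\PP^{r-1}$. Since $\mathfrak f$ annihilates the module and $f \in I_{X_{i-1}}$, we have $\mathfrak f f \subset J_{i-1} \subset I$. Thus $(I:f)$ contains $\mathfrak c + \mathfrak f$. Adding to $\mathfrak c$ a sequence of $c$ general forms of $\mathfrak f$ of degree $C(d_i+1)$, we obtain a complete intersection of height $r-1$ inside $(I:f)$. The Hilbert function of its quotient is bounded by the product of the degrees, so
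\begin{equation} \label{upper}
h_{R/(I:f)}(w-j_i) \leq C^{r-1}(d_i+1)^c \leq (2C)^r d_i^{\,c}.
\end{equation}

Now apply Lemma \ref{type bound} with $J = J_i$ and $j = j_i$. By (\ref{right}), (\ref{HF of J}), (\ref{lower}) and (\ref{upper}), it gives
\[
t \binom{j_i-\rho_i+c}{c} \leq (t-1)s_i + (2C)^r d_i^{\,c},
\]
contradicting (\ref{D3}).

\medskip

\noindent \underline{\it Step 3}: {\it $X_N$ lies on no quadric.} Suppose that $f \in I_{X_N}$ is a non-zero quadric. By Step 2 and the choice of $\mu$, the function $h_{R/(J_N:f)}$ has a constant value $\kappa$ in degrees $\geq \mu$. This range includes $j_N-2$ and $w-j_N$. By (\ref{ends}) we have $f \notin I$, so $L^{j_N-2}f \notin I$, and therefore $\kappa \geq 1$. Since $s_N = 0$, Lemma \ref{type bound} gives
\[
t\kappa \leq h_{R/(I:f)}(w-j_N) \leq \kappa,
\]
which is impossible.

\medskip

By Step 2 and (\ref{HF of J}), every $p_{X_i} - P_i$ is constant. So Proposition \ref{config realizes} applies, and $M$ is realizable over $k$.
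\end{proof}


\section{Gorenstein algebras} \label{gor sect}

We keep the sequence $\underline b$ of the previous section. Of its properties we will only use (\ref{ends}) and $b_s = b_{s+1} = s$.

Fix an integer $m$ greater than all the $b_j$, let $S = k[x_0,\dots,x_m]$, and put
\[
\sigma_j = \dim S_j = \binom{j+m}{j}, \qquad \tau_j = \sigma_j - \sigma_{j-1} = \binom{j+m-1}{j}.
\]
Fix $\delta > \max \{ \sigma_{w+1}, 2w+4 \}$ and put $e = \delta+w+1$. Define $\underline \beta = (\beta_0,\dots,\beta_{e-1})$ by
\[
\beta_j = \sigma_j \quad (j \leq \delta), \qquad \beta_{\delta+i} = \sigma_{\delta+i} - \sigma_i + b_i \quad (0 \leq i \leq w).
\]
Setting $\beta_e = 0$, define $\underline h = (h_0,\dots,h_e)$ by
\[
h_j = \beta_j + \beta_{e-j}.
\]
The point of passing to $\underline \beta$ is that it agrees with the Hilbert function of $S$ far beyond the middle degree. This will allow us to separate the two summands of $h_j$.

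\begin{lemma} \label{shift}
The sequence $\underline \beta$ is level over $k$ if and only if $\underline b$ is.
\end{lemma}

\begin{proof}
Let $\mathfrak m = (x_0,\dots,x_m)$. If $S/I$ is level with Hilbert function $\underline b$, then $S/(x_0^\delta I + \mathfrak m^e)$ has Hilbert function $\underline \beta$. A form of degree less than $e-1$ that represents a socle element must be divisible by $x_0^\delta$. Its quotient by $x_0^\delta$ represents a socle element of $S/I$ of degree less than $w$, so it lies in $I$. Hence this algebra is level.

Conversely, let $S/J$ be level with Hilbert function $\underline \beta$. From the expansion
\[
\beta_{\delta+s} = \sum_{j=s+1}^{\delta+s} \binom{j+m-1}{j} + \sum_{j=1}^{s} \binom jj
\]
we see that the growth from degree $\delta+s$ to the next degree is maximal. By the theorems of Macaulay and Gotzmann, $S/(J_{\leq \delta+s})$ has Hilbert polynomial $\sigma_j - \sigma_{j-\delta} + s$. So the forms in $J_{\leq \delta+s}$ have a GCD, $f$, of degree $\delta$.

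Let $B = S/(J:f)$. Up to a shift, $B$ is a non-zero submodule of $S/J$, so it is level of socle degree $w$. If $\kappa_i$ is the dimension of the image of $J_{\delta+i}$ in $S/(f)$, then
\[
h_B(i) = b_i + \kappa_i \qquad (0 \leq i \leq w).
\]
We have $\kappa_i = 0$ for $i \leq s$. So $h_B(s) = s$, and Macaulay's theorem gives $\kappa_i \leq h_B(i) \leq s < m$ for $s \leq i \leq w$. If $g \in J_{\delta+i}$ is not divisible by $f$, then $(f):g$ is a proper principal ideal. It contains at most one linear form up to scalars, and so $\kappa_{i+1} \geq m$. It follows that $\kappa_i = 0$ for all $i<w$. In particular, we may regard $B$ as a quotient of $R$.

It remains to show that $B$ has type $t$. Let $Y = B^\vee$. By (\ref{ends}) we have $\dim Y_1 = tr$ and $\dim Y_2 = t\binom{r+1}{2}$. Present $Y$ using a basis of $Y_0$, and pass to the initial module of the relations for a monomial order. We obtain a module $\bigoplus_l R/\mathfrak a_l$ with the same Hilbert function, where the $\mathfrak a_l$ are monomial ideals. Let $u_l = \dim (R/\mathfrak a_l)_1$. Then
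\[
t\binom{r+1}{2} \leq \sum_l \binom{u_l+1}{2} \leq \frac{r+1}{2} \sum_l u_l = t \binom{r+1}{2}.
\]
So $t$ of the ideals $\mathfrak a_l$ vanish in degrees $\leq 2$, and the others contain $R_1$. Since the standard monomials give a basis of $Y$, there is a subspace $V \subset Y_0$ of dimension $t$ such that $R_j \otimes V \rightarrow Y_j$ is bijective for $j = 1,2$.

For $y \in Y_0$, let $\xi_i \in R_1 \otimes V$ correspond to $x_iy$. Then $x_j\xi_i = x_i\xi_j$ in $R_2 \otimes V$, so there is a $v \in V$ with $\xi_i = x_i \otimes v$ for all $i$. Thus $y-v$ lies in the socle of $Y$. This socle is concentrated in degree $w$, because $B$ is cyclic. Hence $y = v$, so $Y_0 = V$, and $B$ has Hilbert function $\underline b$.
\end{proof}

One direction of the next result is the trivial extension construction of \cite{St}. The other begins by combining the theorems of Green and Macaulay with Gorenstein symmetry, as in \cite{MNZ, MZ3}.

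\begin{proposition} \label{gor prop}
The sequence $\underline h$ is Gorenstein over $k$ if and only if $\underline \beta$ is level over $k$.
\end{proposition}

\begin{proof}
Let $B'$ be level with Hilbert function $\underline \beta$. The trivial extension of $B'$ by its dual module, with the generators of the latter placed in degree 1, is a standard graded Gorenstein algebra with Hilbert function $\underline h$.

Conversely, let $A = \widetilde R/\mathfrak a$ be Gorenstein with Hilbert function $\underline h$, where $\widetilde R$ is a polynomial ring in $h_1$ variables. Note that
\[
h_j = \sigma_j + \sigma_{e-j} \qquad (w+1 \leq j \leq \delta).
\]
Let $L$ be a general linear form, and let $c_j = h_{A/LA}(j)$. The maps $\times L : A_{j-1} \rightarrow A_j$ and $\times L : A_{e-j} \rightarrow A_{e-j+1}$ are dual to each other, so $c_j - c_{e+1-j} = h_j - h_{j-1}$. Taking $j$ to be $u = w+2$, we obtain
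\[
\tau_u - c_u = \tau_\delta - c_\delta .
\]
Call this number $\epsilon$. Since $h_\delta = \binom{\delta+m}{\delta} + \sigma_{w+1}$ and $\sigma_{w+1} < \delta$, Green's theorem gives $\epsilon \geq 0$. If $\epsilon > 0$, then $c_u \leq \tau_u - 1$, and repeated use of Macaulay's theorem gives $c_\delta \leq \tau_\delta - \tau_{\delta-u}$. Then $\tau_u \geq \epsilon \geq \tau_{\delta-u}$, which contradicts $\delta > 2u$. So $\epsilon = 0$, and Macaulay's theorem now forces $c_j = \tau_j$ for $u \leq j \leq \delta$.

Let $\mathfrak a' = (\mathfrak a_{\leq \delta})$. By Lemma \ref{persist}, applied to $(\mathfrak a,L)$ in degree $\delta-1$, the ring $\widetilde R/(\mathfrak a',L)$ has Hilbert polynomial $\tau_j$. Since $L$ is general, the Hilbert polynomial of $\widetilde R/\mathfrak a'$ is $\sigma_j$ plus a constant. By Lemma \ref{hypersurface}, $\mathfrak a'$ is contained in the ideal of a linear space of dimension $m$. So there is an ideal $\mathfrak y \subset A$, generated by linear forms, such that $B' = A/\mathfrak y$ is a quotient of $S$ that agrees with $S$ in degrees $\leq \delta$.

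Let $\mathfrak z = (0:_A \mathfrak y)$. Then $\mathfrak z_j$ is the orthogonal complement of $\mathfrak y_{e-j}$, and $\mathfrak z$ is the dual module of $B'$, with $\mathfrak z_j \cong (B'_{e-j})^*$. We claim that $\mathfrak z = \mathfrak y$.

Put $n = \lfloor e/2 \rfloor$, so that $w+2 \leq n \leq \delta$. Every non-zero $x \in S_1$ is injective on $B'_{e-n}$, so any lift of $x$ to $A_1$ maps $\mathfrak z_{n-1}$ onto $\mathfrak z_n$. Hence the image in $B'_n = S_n$ of an element of $\mathfrak z_n$ is divisible by every non-zero linear form, and is therefore zero. So $\mathfrak z_n \subset \mathfrak y_n$. Both spaces have dimension $\sigma_{e-n}$, so they are equal.

It follows that $\mathfrak y_1 \mathfrak y_1 A_{n-1} = \mathfrak y_1 \mathfrak y_n = 0$. Since $A$ is Gorenstein of socle degree $e \geq n+1$, we get $\mathfrak y^2 = 0$, that is, $\mathfrak y \subset \mathfrak z$. If $g \in \mathfrak z_j$ with $j \leq n$, then $gA_{n-j} \subset \mathfrak z_n = \mathfrak y_n$, so the image of $g$ in $B'_j = S_j$ is zero. Thus $\mathfrak z_j = \mathfrak y_j$ for $j \leq n$. Taking orthogonal complements gives the same equality for $j \geq e-n$, and the claim follows.

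The dual module of $B'$ is therefore generated in a single degree, so $B'$ is level. Also $h_j = h_{B'}(j) + h_{B'}(e-j)$ for all $j$. For $j \leq \delta$ we know that $h_{B'}(j) = \sigma_j = \beta_j$. For $j > \delta$ we have $e-j \leq \delta$, so $h_{B'}(j) = h_j - \beta_{e-j} = \beta_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $M$ be the matroid given by Theorem \ref{mnev}. In the trivial case set aside at the start of Section \ref{level sect}, take $\underline b = \underline h = (1,1,2,1,1)$, which violates Macaulay's bound. Otherwise take the sequences constructed above, all of whose parameters were computed from $M$ alone. Proposition \ref{level exists} and Theorem \ref{level thm} give the equivalence of (1) and (2), as well as the statement about the WLP. Lemma \ref{shift} and Proposition \ref{gor prop} give the equivalence of (2) and (3).
\end{proof}

There is also an easy reduction in the opposite direction. Given a sequence, the rank conditions on the pairings (\ref{pairing}) are equations and inequations, with integer coefficients, in the coordinates of the $\lambda_\alpha$. The inequations can be turned into equations by adding variables. Hence one can compute an affine scheme of finite type over $\mathbb Z$ that has a $k$-point exactly when the sequence is level over $k$.

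Define the {\em characteristic set} of a sequence to be the set of characteristics of the fields over which it is level. By extension of scalars, it is enough to consider infinite fields. The conjecture of \cite{MZ4} asserts that this set is always either empty or everything.

\begin{corollary} \label{characteristics}
A set is the characteristic set of some sequence if and only if it is a finite set of primes, or consists of 0 and all but finitely many primes. Every such set arises from a sequence of type 1, that is, for Gorenstein algebras. It also arises from a sequence that forces the WLP for level algebras.
\end{corollary}

\begin{proof}
Necessity follows from the reduction just described, since the image in $\operatorname{Spec} \mathbb Z$ of a scheme of finite type is constructible. For sufficiency, apply Theorem \ref{main} to $\operatorname{Spec} \mathbb Z/(n)$ and to $\operatorname{Spec} \mathbb Z[1/n]$, for $n \geq 1$.
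\end{proof}

The dependence on the field persists in a fixed characteristic.

\begin{corollary}
For every number field $K$ there is a sequence which is Gorenstein over a field $k$ of characteristic zero if and only if $K$ embeds in $k$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the minimal polynomial of an algebraic integer generating $K$.
\end{proof}

\begin{corollary} \label{H10}
Let $k$ be an infinite field. If one of the following problems is decidable, then all of them are:
\begin{enumerate}
\item whether a polynomial system with integer coefficients has a solution in $k$;
\item whether a sequence is Gorenstein over $k$;
\item whether a sequence is level over $k$;
\item whether a sequence is level over $k$ and forces the WLP for level $k$-algebras.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{main} reduces (1) to each of the other problems, and we have seen that (2) and (3) reduce to (1). The rank of $\times L$ in a given degree is the rank of the pairing (\ref{pairing}) for the functionals $G \mapsto \lambda_\alpha(LG)$ on $R_{w-1}$. So failure of the WLP in that degree means that certain minors vanish identically in the coefficients of $L$. This is again a polynomial condition on the $\lambda_\alpha$. Hence (4) is decided by finitely many instances of (1).
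\end{proof}

\begin{remark}
i) For $k = \mathbb Q$, problem (1) is Hilbert's tenth problem over the rationals. A negative solution is given in the recent preprint \cite{OA}. Granting that result, which is used nowhere else in this paper, no algorithm recognizes the Hilbert functions of artinian Gorenstein $\mathbb Q$-algebras. Over an algebraically closed field, all four problems are decidable by elimination.

ii) The sequence $\underline h$ is not unimodal, since $\sigma_j + \sigma_{e-j}$ is strictly convex and symmetric. So our Gorenstein algebras fail the WLP, in agreement with the numerical characterization in \cite{Ha} of the Hilbert functions of Gorenstein algebras with the WLP. Theorem \ref{main} shows that this characterization has no field-independent analogue for level algebras with the WLP.
\end{remark}

The codimension and the socle degree of our sequences grow with $\mathfrak X$, and we have made no attempt to keep them small. Also, in problem (4) the difficulty that we exhibit lies in deciding whether the sequence occurs. This leaves two natural problems open.

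\begin{question}
{\em Does Theorem \ref{main} hold in some fixed codimension? In characteristic zero, is there a numerical test for forcing the WLP that is valid for the sequences already known to be level?}
\end{question}


\end{document}
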